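# A short proof that Best Fit has random-order ratio at most 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hebbar, Khan and Sreenivas proved that Best Fit, run on a uniformly random ordering of any bin packing instance, uses at most $(3/2-\varepsilon)\,\mathrm{OPT}+o(\mathrm{OPT})$ bins in expectation, where $\varepsilon\approx10^{-9}$. We give a short, self-contained proof of this theorem with $\varepsilon=1/6$. The same proof applies to First Fit. The only probabilistic estimate is the variance of a sum of independent random variables.

## 1. Introduction

An instance $I$ of bin packing is a finite multiset of items with sizes in $(0,1]$. We write $\mathrm{OPT}(I)$ for the least number of unit bins that hold them. *Best Fit* puts each arriving item into the fullest bin in which it fits, and *First Fit* puts it into the oldest such bin. Both open a new bin only when the item fits nowhere.

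Let $I_\sigma$ denote $I$ in uniformly random order, and let $\mathcal A(I_\sigma)$ be the number of bins that an algorithm $\mathcal A$ uses on it. The *random-order ratio* of $\mathcal A$ is

$$\limsup_{m\to\infty}\ \sup_{I:\ \mathrm{OPT}(I)=m}\frac{\mathbb E[\mathcal A(I_\sigma)]}{m}.$$

### Previous results

In adversarial order, both algorithms have asymptotic ratio $17/10$ [6]. Kenyon [7] introduced the random-order ratio and showed that for Best Fit it lies between $1.08$ and $3/2$. Better upper bounds were later obtained when all items exceed $1/3$ [1, 2], and when all items lie in $(1/4,1/2]$ [2].

For general instances, the best upper bound I know of is $3/2-\varepsilon$ with $\varepsilon\approx10^{-9}$. This is the main theorem of Hebbar, Khan and Sreenivas [5, Theorem 1], and I know of no other proof of it. The lower bound was raised to $1.10$ in [1], to $1.144$ in [5], and to $1.1558$ by Epstein and Levin [3].

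### What is new

**Theorem.** *Let $\mathcal A$ be Best Fit (with any tie-breaking rule) or First Fit. For every $\delta>0$ there is a constant $C_\delta$ such that every instance $I$ satisfies*

$$\mathbb E[\mathcal A(I_\sigma)]\le\Big(\frac43+\delta\Big)\mathrm{OPT}(I)+C_\delta .$$

*Consequently $\mathbb E[\mathcal A(I_\sigma)]\le\frac43\mathrm{OPT}(I)+o(\mathrm{OPT}(I))$, uniformly over all instances.*

This gives the main theorem of [5] with $\varepsilon=1/6$. For First Fit, I am not aware of an earlier bound below $17/10$.

The proof in [5] rests on Kenyon's theorem on the optimum of a random prefix, which is derived from stochastic upright matching. It then distinguishes six cases, and it counts and analyses three kinds of patterns of consecutive items. The proof below needs none of these ingredients and uses no outside result on bin packing or matching.

### The idea

Suppose that some old bin has free space about $g$ throughout a time interval. Then a bin opened in that interval can reach load about $1-g$ only through items larger than about $g$, since smaller items prefer the old bin. For $g\ge1/4$, giving those larger items weights $\frac13$, $\frac23$ or $1$ yields the ratio $4/3$. For $g<1/4$, volume yields the same ratio. A pigeonhole argument shows that time can be cut into boundedly many intervals so that this reasoning covers almost all bins. Randomness is needed only to ensure that each interval receives its fair share of the weight.

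Several ingredients are borrowed. Weight functions are classical [6] and were used for random order in [5]. Our thresholds follow the linear grouping of Fernandez de la Vega and Lueker [4]. Kenyon [7] introduced the ideas of tracking when small items stop entering lightly loaded bins and of comparing a time interval with the whole instance. Continuous arrival times and pigeonholing over scales are standard devices.

## 2. Proof of the theorem

We identify an item with its size. The *gap* of a bin is $1$ minus its load. We use only the following property, which both algorithms have. In it, a bin about to be opened counts as empty and as the youngest bin.

> **(P)** An item is never put into a bin $B$ if it fits into a bin that is both older and strictly fuller than $B$.

Give the items independent uniform arrival times in $(0,1]$. The times are almost surely distinct, and they induce a uniformly random order. "At time $t$" means after all items with arrival time at most $t$ have been packed.

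Let $m=\mathrm{OPT}(I)\ge1$, and let $N$ be the number of bins that the algorithm uses. Fix an integer $k\ge2$.

### Step 1. Classes and weights

At most $3m$ items exceed $1/4$. Hence there are thresholds

$$\tfrac14=g_0<g_1\le g_2\le\dots\le g_k=1$$

such that each open interval $(g_{i-1},g_i)$ contains at most $3m/k$ items. Explicitly, let $q=\lfloor 3m/k\rfloor+1$. For $i\ge1$, let $g_i$ be the $(iq)$-th smallest of the items exceeding $1/4$, or $1$ if there are fewer than $iq$ such items.

A nonempty bin has *class* $0$ if its gap is less than $1/4$, and *class* $i\ge1$ if its gap lies in $[g_{i-1},g_i)$. The class of a bin never increases with time.

Each class $i$ has a weight function $w_i$. Put $w_0(x)=\frac43x$. For $i\ge1$, write $a=g_{i-1}$ and $b=g_i$. Put $w_i(x)=0$ for $x\le a$, and for $x>a$ put

$$
w_i(x)=\begin{cases}
1/3&\text{if } x\le (1-b)/2,\\
2/3&\text{if } (1-b)/2<x\le 1-b,\\
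1&\text{if } x>1-b.
\end{cases}
$$

These functions do not depend on the arrival times. Let $w_i(I)$ be the total weight of all items. For a time interval $J$, let $w_i(J)$ be the total weight of the items that arrive in $J$.

**Lemma 1.** *For every $i$, we have $w_i(I)\le W:=\big(\frac43+\frac3k\big)m$.*

*Proof.* For $i=0$, this holds because the total size of the items is at most $m$.

Let $i\ge1$. The items smaller than $b$ weigh at most $3m/k$ in total, since only those in $(a,b)$ have positive weight. So it suffices to show that in each bin of an optimal packing, the items of size at least $b$ weigh at most $4/3$. As $b>1/4$, the bin has at most three such items.

- One item weighs at most $1$.
- If there are two, each has size at most $1-b$. They weigh at most $\frac23+\frac23$.
- If there are three, any two have total size at most $1-b$. So the largest is at most $1-b$, and the other two are each at most $(1-b)/2$. They weigh at most $\frac23+\frac13+\frac13$. ∎

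**Lemma 2.** *Let $J=(s,t]$ be a time interval.*

*(a) At most $\frac32w_0(J)+1$ bins are opened in $J$.*

*(b) Suppose that $i=0$, or that some bin opened by time $s$ has class $i$ throughout $[s,t]$. Then at most $w_i(J)$ of the bins opened in $J$ have class at most $i$ at time $t$.*

*Proof.* At time $t$, the bins opened in $J$ contain only items that arrived in $J$.

(a) By (P), a bin is opened only for an item that fits into no existing bin. So any two bins have total load greater than $1$. Hence all bins but at most one have load greater than $1/2$, and thus $w_0$-weight greater than $2/3$.

(b) Let $B$ be a bin that is opened in $J$ and has class at most $i$ at time $t$. It suffices to show that $B$ has $w_i$-weight at least $1$ at time $t$. For $i=0$, this holds because its load exceeds $3/4$.

Let $i\ge1$, and let $A$ be the bin in the hypothesis, whose gap stays in $[a,b)$. Consider the items that were put into $B$ when its gap was still at least $b$, including its first item. The gap of $B$ is below $b$ at time $t$, so these items arrive by time $t$ and have total size greater than $1-b$.

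Each of these items is larger than $a$. Otherwise it would have fitted into $A$, which was older and strictly fuller than $B$, contrary to (P). Therefore:

- If there is one such item, it exceeds $1-b$ and weighs $1$.
- If there are two, the larger exceeds $(1-b)/2$. They weigh at least $\frac23+\frac13$.
- If there are three or more, each weighs at least $\frac13$. ∎

### Step 2. Each interval gets its share of the weight

Let $D=k^2$. For $\ell=0,1,\dots,D$, cut $(0,1]$ into $D^\ell$ equal intervals of the form $(s,t]$, and call them the intervals of *level* $\ell$. Define

$$\Delta=\max_{i,J}\Big|\,w_i(J)-|J|\,w_i(I)\Big|,$$

where $0\le i\le k$, the interval $J$ ranges over all levels, and $|J|$ is its length. By Lemma 1, all such $i$ and $J$ satisfy

$$w_i(J)\le |J|\,W+\Delta. \tag{1}$$

Each $w_i(J)=\sum_{x\in I}w_i(x)\,\mathbf 1[x\text{ arrives in }J]$ is a sum of independent random variables. Its mean is $|J|\,w_i(I)$, and its variance is at most $\sum_x w_i(x)^2\le\frac43W\le4m$. The number of pairs $(i,J)$ depends only on $k$. Hence

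$$\mathbb E[\Delta^2]\le\sum_{i,J}\operatorname{Var}\big(w_i(J)\big)=O_k(m),\qquad\text{so}\qquad\mathbb E[\Delta]=O_k(\sqrt m). \tag{2}$$

This is the only use of randomness. From now on, fix the arrival times.

### Step 3. Choosing a level

For a bin $B$, let $c_\ell(B)$ be its class at the end of the level-$\ell$ interval in which it was opened. As $\ell$ grows, this moment can only move earlier, so

$$0\le c_0(B)\le c_1(B)\le\dots\le c_D(B)\le k .$$

Thus each bin has $c_{\ell-1}(B)\ne c_\ell(B)$ for at most $k$ of the $k^2$ values $\ell=1,\dots,D$. By averaging, there is an $\ell$ for which at most $N/k$ bins have $c_{\ell-1}(B)\ne c_\ell(B)$. Fix this $\ell$. It may depend on the arrival times, which is harmless because (1) holds at every level.

Call the intervals of level $\ell-1$ *blocks* and those of level $\ell$ *windows*. Each block consists of $k^2$ windows. Call a bin *stable* if $c_{\ell-1}(B)=c_\ell(B)$. At least $(1-1/k)N$ bins are stable. A stable bin keeps the class $c_\ell(B)$ from the end of the window in which it was opened until the end of the enclosing block.

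### Step 4. Counting the stable bins

The *type* of a window is the largest value of $c_\ell(B)$ over the stable bins $B$ opened in it, or $0$ if there are none. Call a window *exceptional* if its type is nonzero and it is the first window of that type in its block. At most $k$ of the $k^2$ windows of a block are exceptional, so the exceptional windows have total length at most $1/k$.

Let $J$ be a non-exceptional window of type $i$. If $i\ge1$, a stable bin of class $i$ was opened in an earlier window of the same block, and that bin has class $i$ from the start of $J$ to its end. So Lemma 2(b) applies, whether $i\ge 1$ or $i=0$. Every stable bin opened in $J$ has class at most $i$ at the end of $J$. By (1), the number of stable bins opened in $J$ is therefore at most

$$|J|\,W+\Delta .$$

If $J$ is exceptional, Lemma 2(a) and (1) bound this number by

$$\tfrac32\big(|J|\,W+\Delta\big)+1 .$$

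There are at most $D^D$ windows, and their total length is $1$. Summing over them gives

$$\Big(1-\frac1k\Big)N\ \le\ \Big(1+\frac1{2k}\Big)W+D^D\Big(\frac32\Delta+1\Big). \tag{3}$$

Inequality (3) holds for every choice of distinct arrival times. Taking expectations and using (2), we obtain

$$\mathbb E[N]\ \le\ \frac{2k+1}{2k-2}\Big(\frac43+\frac3k\Big)m+O_k(\sqrt m).$$

Given $\delta>0$, choose $k$ so large that the coefficient of $m$ is at most $\frac43+\frac\delta2$. The last term is at most $\frac\delta2m+C_\delta$ for a constant $C_\delta$ that depends only on $\delta$. This proves the theorem. ∎

## 3. Remarks

The proof does not depend on these remarks.

**High probability.** Combining (2), (3) and Markov's inequality for $\Delta^2$ gives $\Pr[N>(\frac43+\delta)m]=O_\delta(1/m)$.

**An additive term is necessary.** Nikoleit, Anand, Naredla and Röglin [8] give instances with $\mathrm{OPT}=2$ on which Best Fit in random order uses at least three bins with probability tending to $1$.

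**The constant $4/3$ is the limit of this argument.** We used only that the items are spread evenly over time, in the sense that $\Delta=o(m)$. Under that assumption alone, $4/3$ cannot be improved.

To see this, fix $r$ and let $z_j=2^{j-r}/12$ for $j=1,\dots,r$. For each $j$ in turn, list the pair $\frac12-z_j,\ \frac14+z_j$ three times, followed by three more copies of $\frac14+z_j$. Repeat the whole list $T$ times, with equally spaced arrival times. Then $\Delta$ stays bounded as $T\to\infty$.

All items exceed $1/4$, and each listed pair or triple has total size between $3/4$ and $1$. So both algorithms give each pair and each triple its own bin, and use $4rT$ bins. On the other hand, $\frac12-z_{j+1}$ fits together with two copies of $\frac14+z_j$. This packs all but nine items of one copy of the list into $3(r-1)$ bins, and the remaining nine fit into four bins. Hence $\mathrm{OPT}\le(3r+1)T$, and the ratio is at least $4r/(3r+1)$.

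A better bound must therefore use finer properties of a random order. The exact random-order ratio of Best Fit remains open: it lies between $1.1558$ [3] and $4/3$.
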